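\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\Kee}{\mathbb K}
\newcommand{\Zee}{\mathbb Z}
\newcommand{\Cee}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fii}{\mathfrak i}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ib}{\overline{\mathfrak i}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Simple modular Lie (super)algebras of polynomial growth]{The classification of simple $\Zee$-graded Lie (super)algebras of polynomial growth in~positive characteristic}
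\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over $\Cee$, the simple $\Zee$-graded Lie algebras of polynomial growth were classified by Kac and Mathieu. We prove the analog of their theorem over any algebraically closed field of characteristic $p>3$, with no assumption on generators. Such an algebra is (1) finite-dimensional, or (2) a twisted loop algebra, or (3) a vectorial algebra which is a union of finite-dimensional simple algebras of one Cartan or Melikyan type. For Lie algebras in any characteristic $p>0$, and for Lie superalgebras if $p>2$, we prove that a simple $\Zee$-graded algebra of polynomial growth is either a twisted loop algebra or a limit of finite-dimensional simple $\Zee$-graded algebras. This part uses no classification results. In particular, every simple stringy superalgebra of odd characteristic is a loop superalgebra.
\end{abstract}

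\subjclass[2020]{Primary 17B50, 17B70; Secondary 17B65, 17B66}
\keywords{Modular Lie superalgebra, polynomial growth, loop algebra, vectorial Lie algebra.}

\maketitle
\tableofcontents

\section{The problem. Results. Steps of the proof}

Leites and Shchepochkina \cite{LSh} treat the classification of simple vectorial Lie superalgebras as a part of a larger Main Problem: find all simple $\Zee$-graded Lie (super)algebras of polynomial growth. They work over $\Cee$, and point to fields of positive characteristic as the next goal.

For complex Lie algebras, the answer was conjectured by Kac, who proved it for algebras generated in degrees $\pm1$, see \cite{K1}. Mathieu \cite{M1,M2} removed all assumptions on generators. There are four types: finite-dimensional algebras, twisted loop algebras, vectorial algebras of series $W$, $S$, $H$, $K$, and the Witt algebra. Both proofs rely on weight theory in characteristic $0$, and we know of no published modular version. Here we give one.

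\subsection{Conventions}
\textbf{The ground field $\Kee$ is algebraically closed of characteristic $p>0$.} If $p=2$, all odd parts are assumed to be zero. ``Algebra'' means Lie algebra or Lie superalgebra.

Unless otherwise stated, algebras and modules are $\Zee$-graded with finite-dimensional components. ``Homogeneous'' refers to both degree and parity. Subalgebras, ideals and submodules are spanned by homogeneous elements, and ``simple'' and ``irreducible'' are understood accordingly. Simple algebras are not abelian. By $V^*$ we denote the graded dual of $V$. Set
\[
V_{[a,b]}:=\bigoplus_{a\le n\le b}V_n,\qquad V[c]:=V_{[-c,c]}.
\]
A module $V$ is said to be
\begin{itemize}
\item \emph{of polynomial growth} if $\dim V_n=O(|n|^d)$ for some $d$;
\item \emph{bounded} if $\sup_n\dim V_n<\infty$;
\item \emph{one-sided} if $V_n=0$ for all $n\ll0$, or for all $n\gg0$;
\item \emph{periodic} if it has an even automorphism of non-zero degree.
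\end{itemize}

\subsection{Examples}
Besides the finite-dimensional simple algebras, there are two sources of examples.

1) \emph{Loop algebras}. Let $\fs$ be a finite-dimensional algebra which is simple as an ungraded (super)algebra and is graded by $\Zee/N$; here $p$ may divide $N$. Its (twisted) loop algebra is $\bigoplus_{n\in\Zee}\fs_{n\bmod N}\,t^n$.

2) \emph{Vectorial algebras}. These are the simple algebras of \emph{finite depth}: $\fg_n=0$ for $n\ll0$. If $\fg\ne\fg_0$, then $\fg_{\ge0}$ is a proper subalgebra of finite codimension, and $\fg$ is realized in the usual way by vector fields with divided power coefficients.

Over $\Cee$ there are also the \emph{stringy} (super)algebras, which contain the Witt algebra. For $p>2$, the algebra $\mathfrak{witt}:=\mathfrak{der}\,\Kee[t,t^{-1}]$ is linear over $\Kee[t^p,t^{-p}]$, and is itself a loop algebra.

\subsection{Our results}

\begin{Theorem}[Any characteristic $p>0$]\label{thA}
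Let $\fg$ be a simple Lie (super)algebra of polynomial growth. Then one of the following holds.

\emph{1)} $\fg$ is a loop algebra.

\emph{2)} $\fg$ is a limit of finite-dimensional simple algebras. That is, for every $r\ge0$ there are a subalgebra $\fa\supset\fg[r]$ and an ideal $\fm$ of $\fa$ such that $\fm[r]=0$ and $\fa/\fm$ is finite-dimensional and simple.

If $\fg$ is finitely generated, then it is a loop algebra or is finite-dimensional.
\end{Theorem}

\begin{Corollary}[No new stringy superalgebras]\label{corS}
Let $p>2$. A simple Lie superalgebra of polynomial growth containing $\mathfrak{witt}$ as a graded subalgebra, with $\deg t\neq0$, is a loop superalgebra.
\end{Corollary}

\begin{Theorem}[The Kac--Mathieu theorem for $p>3$]\label{thB}
Let $p>3$. Any simple $\Zee$-graded Lie algebra of polynomial growth is, up to reversal of the grading, one of the following:

\emph{1)} a finite-dimensional simple Lie algebra, hence of classical, Cartan or Melikyan type;

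\emph{2)} a loop algebra of such an algebra;

\emph{3)} a vectorial algebra which is the union of an increasing chain of finite-dimensional simple graded subalgebras. Either all of them belong to one of the Cartan series $W$, $S$, $H$, $K$ and have the same number of indeterminates, or $p=5$ and all of them are Melikyan algebras.
\end{Theorem}

\subsection{What is not proved}
We do not list the isomorphism classes inside types 2) and 3) of Theorem~\ref{thB}. For cyclic gradings of the classical algebras, see \cite{KY}.

For $p=2,3$, and for superalgebras, the finite-dimensional simple algebras are not classified. In these cases we prove that the limits in Theorem~\ref{thA} are vectorial only under an extra hypothesis, see Proposition~\ref{depth}. That hypothesis would follow from a positive answer to a purely finite-dimensional question.

\textbf{Open problem}. Does every finite-dimensional simple $\Zee$-graded Lie (super)algebra $\fs$ have a proper graded subalgebra whose codimension is bounded in terms of $p$ and $\dim\fs_0$?

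\subsection{The steps of the proof}

\textbf{Step 1}. A bounded irreducible module over a finitely generated algebra is finite-dimensional or periodic. The reason is that finitely generated subgroups of $\Kee$ are finite, so the traces on the components must repeat.

\textbf{Step 2}. A finiteness lemma, based on the fact that $p$th powers of even derivations are derivations.

\textbf{Step 3}. Construction of a bounded module. If $\fg_n$ is large, then most of it commutes with any given element of degree close to $-n$. Together with polynomial growth, this forbids large triangular matrices of brackets. Step 2 turns this restriction into a bounded module.

\textbf{Step 4}. The finitely generated case. Existence of a non-nilpotent element of degree $0$ in the general case.

\textbf{Step 5}. Approximation of $\fg$ by finitely generated simple subquotients; proof of Theorem~\ref{thA}.

\textbf{Step 6}. Finiteness of depth; proof of Theorem~\ref{thB}. Only here do we use the classification of finite-dimensional simple Lie algebras.

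\section{Background}

\subsection{Finitely generated algebras}\label{letters}
Let $\fa$ be generated by $\fa[c]$, where $c\ge1$. Fix a homogeneous basis $G$ of $\fa[c]$. We call its elements \emph{letters}, and their products in $U(\fa)$ \emph{words}. Clearly,
\begin{equation}\label{gap}
\text{if $V[c]=0$, then $V_{<0}$ and $V_{>0}$ are submodules of the $\fa$-module $V$.}
\end{equation}

\begin{Lemma}[Rearranging words]\label{words}
\emph{1)} If $V$ is generated by $V[c]$, then
\[
V_n=\sum_{1\le j\le c}\fa_jV_{n-j}\quad\text{and}\quad V_{-n}=\sum_{1\le j\le c}\fa_{-j}V_{-n+j}\qquad\text{for } n>c.
\]

\emph{2)} The space $U(\fa)_0$ is spanned by the words of degree $0$ all of whose right segments have degrees in $[-c,c]$.
\end{Lemma}

\begin{proof}
The bracket of a letter of positive degree with a letter of non-positive degree lies in $\fa[c]$. So such letters commute up to a sign, modulo shorter words. For the first formula of 1), move the positive letters to the left. The second formula is symmetric.

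For 2), rebuild the word from the right, keeping the order of the positive letters and that of the non-positive ones. Take the next positive letter if one remains and the current degree is $\le0$. Otherwise take the next non-positive letter.
\end{proof}

\begin{Lemma}[Local composition series]\label{local}
For any module $V$ and any $a\le b$, there is a finite chain of submodules from $0$ to $V$ in which at most $\dim V_{[a,b]}$ factors have non-zero components in degrees $a,\dots,b$, and these factors are irreducible.
\end{Lemma}

\begin{proof}
Let $V_{[a,b]}\ne0$. Take a submodule $V''$ generated by $V''_{[a,b]}\neq0$, with $\dim V''_{[a,b]}$ least possible. Let $V'$ be the sum of the submodules of $V''$ that vanish in degrees $a,\dots,b$. Then $V''/V'$ is irreducible. Apply induction to $V/V''$.
\end{proof}

\begin{Lemma}[Perfect ideals]\label{perfect}
Let $\fii=[\fii,\fii]$ be an ideal of $\fa$ generated, as an ideal, by $\fii[c]$. Let $V$ be an $\fa$-module of polynomial growth. If $\fii$ kills every irreducible subquotient of $V$, then $\fii V=0$.
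\end{Lemma}

\begin{proof}
Let $W$ be a homogeneous basis of $\fii[c]$. Since $\fii$ is perfect, there is $\lambda$ such that each $w\in W$ is, in $U(\fa)$, a linear combination of products of at most $\lambda$ elements of $G\cup W$, with at least two factors from $W$ in each product. Substitute these expressions for the factors from $W$, and do this $k$ times. Then $w$ becomes a combination of products with at least $2^k$ factors from $W$, whose right segments have degrees of absolute value at most $e:=(k\lambda+1)c$.

Apply such a product to $v\in V_n$, one factor at a time. We never leave $V_{[n-e,n+e]}$. Take the chain of Lemma~\ref{local} for this interval. Each factor from $W$ moves the vector down past at least one irreducible factor of the chain. For large $k$, we have $2^k>\dim V_{[n-e,n+e]}$, and hence $wv=0$.
\end{proof}

\subsection{Three more lemmas}
Here the algebras need not be finitely generated.

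\begin{Lemma}[Uniform simplicity]\label{uniform}
Let $\fg$ be simple and $a\ge0$. There is $\ell$ such that, for every non-zero homogeneous $v\in\fg[a]$, the space $\fg[a]$ lies in the span of the elements $(\ad z_1)\cdots(\ad z_s)v$, where $0\le s\le\ell$ and $z_i\in\fg[\ell]$.
\end{Lemma}

\begin{proof}
Fix the degree and parity of $v$. The required property says that certain linear maps, depending linearly on $v$, are surjective onto the homogeneous components of $\fg[a]$. So it is Zariski open in $v$. Every $v\ne0$ has it for some $\ell$, and an increasing chain of open sets stabilizes.
\end{proof}

A vector $v$ of an $\fa$-module is called \emph{smooth} if $\fa_nv=0$ for all large $|n|$. The smooth vectors form a submodule.

\begin{Lemma}[Smooth modules]\label{smooth}
Let $V$ be an irreducible $\fa$-module with a non-zero smooth vector. Then either $V$ is one-sided, or there are even $z\in\fa_m$ and $z'\in\fa_{-m'}$, where $m,m'>0$, acting injectively on $V$. In the second case, $V$ is bounded.
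\end{Lemma}

\begin{proof}
All vectors of $V$ are smooth. Let $z$ be even and homogeneous, with $\deg z\ne0$. For $a\in\fa$, $v\in V$ and a large power $q$ of $p$, we have
\[
z^qav=az^qv+\big((\ad z)^qa\big)v=az^qv.
\]
So the vectors killed by powers of $z$ form a submodule. Hence $z$ is injective or locally nilpotent on $V$.

The annihilator in $\fa$ of a homogeneous $v\ne0$ has finite codimension. Let $z_1,\dots,z_k$ be a homogeneous basis of a complement. For any ordering of this basis, $V$ is spanned by the vectors $z_1^{a_1}\cdots z_k^{a_k}v$, where $a_i\le1$ for odd $z_i$. Elements of degree $0$ act locally finitely. If no even $z_i$ of negative degree is injective, put the $z_i$ of positive degree on the left; we see that $V_n=0$ for $n\ll0$. The case of positive degree is symmetric.

Finally, if $z$ and $z'$ are injective, then the maps $z^{m'}$ and $(z')^m$ show that $\dim V_n=\dim V_{n+mm'}$ for all $n$.
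\end{proof}

The next lemma is a known variant of Kreknin's theorem, see \cite{Kr,BG}.

\begin{Lemma}[Cyclic gradings]\label{kreknin}
Let $C=[C,C]$ be a finite-dimensional $\Zee/N$-graded algebra. If $C_0$ acts nilpotently on $C$, then $C=0$.
\end{Lemma}

\begin{proof}
Let $H_s$ be the subalgebra generated by $C_s,\dots,C_{N-1}$; it is $C_0$-stable. Then $H_1$ is an ideal, and $C/H_1$ is perfect and nilpotent. So $H_1=C$.

Suppose $H_s=C$, where $1\le s<N$. Then $C=\sum_{s\le t<N}[C,C_t]$. For $s<t<N$, the residue of $s-t$ lies in $[s+1,N-1]$. Hence $C_s\subset H_{s+1}+[C_0,C_s]$. By nilpotency, $C_s\subset H_{s+1}$, so $H_{s+1}=C$. Thus $C=H_N=0$.
\end{proof}

\section{Step 1. Periodicity of bounded modules}

Let $\cU$ be the algebra obtained from $U(\fa)$ by adjoining the parity operator $\sigma$, of degree $0$; for $p=2$, set $\sigma=1$. Let $V$ be an irreducible $\fa$-module. Each non-zero $V_n$ is a simple $\cU_0$-module, and $V$ is the only irreducible graded quotient of $\cU\otimes_{\cU_0}V_n$. Therefore,
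\begin{equation}\label{extend}
\begin{minipage}{0.85\textwidth}
any isomorphism $V_n\simeq V_{n'}$ of non-zero $\cU_0$-modules extends to an even automorphism of $V$ of degree $n'-n$.
\end{minipage}
\end{equation}

\begin{Proposition}[Periodicity]\label{period}
A bounded irreducible module $V$ over a finitely generated algebra $\fa$ is finite-dimensional or periodic. In either case, the image of $\fa$ in $\operatorname{End}V$ is bounded.
\end{Proposition}

\begin{proof}
For $u\in\cU_0$, set $f_u(n):=\tr(u|_{V_n})$.

1) \emph{Each function $f_u$ takes finitely many values.} Finitely generated subgroups of $\Kee$ are finite, so it suffices to show that the values lie in such a subgroup. We may assume that $u=\sigma^\varepsilon x_1\cdots x_l$ with homogeneous $x_i\in\fa$, and we use induction on $l$.

Suppose some $x_i$ has degree $m\neq0$. Modulo shorter products, $u=\pm\sigma^\varepsilon x_iu'$, where $u'$ is the product of the other factors. Further,
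\[
\tr(\sigma^\varepsilon x_iu'|_{V_n})=\pm\tr(\sigma^\varepsilon u'x_i|_{V_{n-m}}).
\]
Hence $f_u(n)\pm f_u(n-m)$ is a fixed linear combination of traces of shorter products on $V_n$ and $V_{n-m}$. So it takes finitely many values. All values of $f_u$ lie in the group generated by these values and $f_u(1),\dots,f_u(|m|)$.

Now let all $x_i$ lie in $\fa_0$. Fix $V_{n_0}\ne0$. For any even $x\in\fa_0$, there is a non-zero polynomial $F(x)=\sum\alpha_ix^{p^i}$ that kills both $\fa[c]$ and $V_{n_0}$. Then $F(x)$ commutes with all letters, and so kills $V$. By the PBW theorem, $\fa_0$ and $\sigma$ generate a finite-dimensional associative algebra of operators on $V$. This algebra has finitely many simple modules, and $f_u(n)$ is a sum of traces of $u$ on them.

2) \emph{Finitely many $u$ suffice to compare the characters of the $V_n$.} By Lemma~\ref{words}, the value $f_u(n)$ is a polynomial in the matrix entries of the maps that the letters induce between the spaces $V_{n+j}$, where $|j|\le c$. This polynomial depends only on $u$ and on the superdimensions of these spaces, for which there are finitely many possibilities. By Hilbert's basis theorem, there is a finite set $E\subset\cU_0$ such that the equalities $f_u(n)=f_u(n')$ for $u\in E$ imply them for all $u\in\cU_0$.

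3) If $\dim V=\infty$, then 1) and 2) give two distinct non-zero components with the same character. Characters of non-isomorphic simple modules over an algebraically closed field are linearly independent. So these components are isomorphic, and \eqref{extend} gives an automorphism $T$ of non-zero degree. Then $V$ is a free $\Kee[T,T^{-1}]$-module of finite rank, and its algebra of $\Kee[T,T^{-1}]$-linear endomorphisms is bounded.
\end{proof}

\begin{Corollary}[Bounded algebras]\label{loop}
A finitely generated bounded simple algebra $\fg$ is finite-dimensional or is a loop algebra.
\end{Corollary}

\begin{proof}
Let $\dim\fg=\infty$, and let $T$ be an even automorphism of the adjoint module of least positive degree $N$. Then $(T-1)\fg$ is an ungraded ideal, and $\fs:=\fg/(T-1)\fg$ is finite-dimensional and $\Zee/N$-graded. The map $x\mapsto\bar x\,t^n$, for $x\in\fg_n$, identifies $\fg$ with $\bigoplus\fs_{n\bmod N}\,t^n$.

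By \eqref{extend}, the non-zero components of $\fs$ are pairwise non-isomorphic simple $\cU_0$-modules. So every $\sigma$-stable ideal of $\fs$ is $\Zee/N$-graded and defines an ideal of $\fg$. Hence $\fs$ is simple.
\end{proof}

\section{Step 2. A finiteness lemma}

Let $\fa$ and $G$ be as in Subsection~\ref{letters}. Let $\cP\subset U(\fa)$ consist of the homogeneous elements of $\fa$ and the powers $a^{p^k}$ of the even homogeneous $a\in\fa$. Every $P\in\cP$ acts on tensor products by the Leibniz rule, and $[P,\fa]\subset\fa$.

\begin{Lemma}[Stabilization]\label{stab}
Let $V^0$ be a subspace of an $\fa$-module, whose components may be infinite-dimensional. Set $V^{k+1}:=V^k+\sum_{g\in G}gV^k$. If there is $s$ such that $PV^0\subset V^s$ for all $P\in\cP$, then $V^N$ is a submodule for some $N$.
\end{Lemma}

\begin{proof}
Since $Pg=\pm gP+[P,g]$ and $[P,g]\in\cP$, induction on $k$ gives
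\begin{equation}\label{shift}
PV^k\subset V^{k+s}\quad\text{for all $k$ and all }P\in\cP.
\end{equation}

In the free associative algebra on $G$, consider the Lie (super)algebra generated by $G$. Choose an ordered basis of it, homogeneous with respect to length, degree and parity. Any word of length $k$ is a linear combination of ordered monomials $b_1^{a_1}\cdots b_t^{a_t}$ of total length $k$, where $a_i\le1$ for odd $b_i$.

Fix a power $q>s$ of $p$. Suppose such a monomial contains a basis element $b_i$ of length $>s$, or has an exponent $a_i\ge q$. Then it has a factor, $b_i$ or $b_i^q$, of length $>s$ whose image lies in $\cP$. By \eqref{shift}, the monomial maps $V^0$ into $V^{k-1}$. Only finitely many monomials are not of this kind. So $V^k=V^{k-1}$ for large $k$.
\end{proof}

\section{Step 3. Construction of a bounded module}\label{step3}

\subsection{The setting}
Let $\fg$ be a simple algebra with $\dim\fg_n=O(|n|^d)$. Let $\fa\subset\fg$ be a subalgebra generated by $\fa[c]$, and let $G$ and $\cP$ be as above. Let $\fii\neq0$ be a perfect ideal of $\fa$ generated, as an ideal, by $\fii[c]$. Let $\fz$ be the center of $\fii$, and set $\ib:=\fii/\fz$. Since $\fii$ is perfect, $\ib$ is non-zero and has zero center. We assume that
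\begin{equation}\label{H}
Y[c]\ne0\text{ for every non-zero $\fa$-submodule }Y\subset\ib.
\end{equation}
Equivalently, the module $\ib^{\,*}$ is generated by $\Xi:=\ib^{\,*}[c]$.

The main example is $\fii=\fa=\fg$. The general setting is needed for algebras $\fg$ that are not finitely generated.

\begin{Theorem}[Existence of a bounded module]\label{main}
One of the following holds.

\emph{1)} The module $\ib^{\,*}$ has a one-sided irreducible subquotient not killed by $\fii$.

\emph{2)} For some algebraically closed field $\Kee'\supset\Kee$, the algebra $\fa\otimes\Kee'$ has a bounded irreducible module not killed by $\fii$.
\end{Theorem}

The proof occupies the rest of this section. Set
\[
b(t):=\sum_{g\in G}\rk(\ad g|_{\fg_t}).
\]
Since $G$ generates $\fa$, we have
\begin{equation}\label{image}
[\fa,\fg]=\sum_{g\in G}[g,\fg].
\end{equation}

\subsection{Two easy cases}
If $b$ is bounded, then so is the module $\fii\subset[\fa,\fg]$, and Lemma~\ref{perfect} gives 2).

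If all vectors of $\Xi$ are smooth, then so are all vectors of $\ib^{\,*}$. Lemma~\ref{perfect} gives an irreducible subquotient not killed by $\fii$. By Lemma~\ref{smooth}, it is one-sided or bounded.

So, reversing the grading if necessary, \textbf{we assume that $b$ is unbounded and that $\fa_n\Xi\ne0$ for arbitrarily large $n>0$.}

\begin{Lemma}[No gaps]\label{nogaps}
For every $N\ge1$, there are $n,m\in[N,N+2c]$ such that $[\fa_n,\ib_{-m}]\ne0$.
\end{Lemma}

\begin{proof}
Set $F(n,m):=[\fa_n,\ib_{-m}]$. For $n,m>c$, Lemma~\ref{words} and the Jacobi identity give
\begin{align*}
F(n,m)&\subset\sum_{1\le j\le c}\big(\fa_jF(n-j,m)+F(n-j,m-j)\big),\\
F(n,m)&\subset\sum_{1\le j\le c}\big(\fa_{-j}F(n,m-j)+F(n-j,m-j)\big).
\end{align*}
Suppose $F$ vanishes on $[N,N+2c]^2$. We show by induction on $n+m$ that $F(n,m)=0$ whenever $n,m\ge N$ and $|n-m|\le c$. Outside the square, $n,m\ge N+c$. Use the first inclusion if $n\ge m$, and the second one otherwise. It follows that $\fa_n\Xi=0$ for $n\ge N+c$, a contradiction.
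\end{proof}

\subsection{Triangular systems}
We call a homogeneous $x\in\fii$ \emph{visible} if $Px\in\fii[c]\setminus\fz$ for some $P\in\cP\cup\{1\}$, where $P$ acts via the adjoint representation.

A \emph{system of length $r$ in the range $(n,D)$} is a collection of homogeneous elements $y_1,\dots,y_r\in\fa$ and $y'_1,\dots,y'_r\in\fii$ such that
\begin{itemize}
\item all the numbers $\deg y_i$ and $-\deg y'_i$ lie in $[n-D,n+D]$;
\item each $[y_i,y'_i]$ is visible;
\item $[y_j,y'_i]\in\fz$ whenever $i<j$.
\end{itemize}

\begin{Lemma}[Systems are short]\label{short}
There is $R$ such that for every $D$ there is $n\ge D$ with no system of length $R$ in the range $(n,D)$.
\end{Lemma}

\begin{proof}
1) \emph{The constants.} Choose $c_1$ so that the centralizer of $\fii[c_1]$ in $\fii[c]$ is $\fz[c]$. Take $\ell$ from Lemma~\ref{uniform} for $a=c+c_1$. Let $\nu$ be the number of sequences of length $\le\ell$ in a homogeneous basis of $\fg[\ell]$. Set
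\[
C_1:=2^\ell\nu|G|,\qquad C_2:=3^{d+1},
\]
and fix $R>12C_1(6C_2+1)$. These constants do not depend on $D$.

2) \emph{The choice of $n$.} Given $D$, take $\Lambda\ge\max(\ell^2,\,2D+c+c_1)$, and set
\[
B(n):=\sum_{|t-n|\le\Lambda}b(t),\qquad B^*(N):=\max_{|n|\le N}B(n).
\]
The function $B^*$ tends to infinity and is $O(N^d)$. So $B^*(3N)\le C_2B^*(N)$ for arbitrarily large $N$. Take such an $N\ge5\Lambda$, and take $n$ with $|n|\le N$ and $B:=B(n)=B^*(N)$. If $N$ is large enough, then
\begin{equation}\label{choice}
|n|\ge D,\qquad R^2\dim\fg[5\Lambda]\le B,\qquad\sum_{|t-2n|\le6\Lambda}b(t)\le6C_2B.
\end{equation}
Suppose there is a system of length $R$ in the range $(|n|,D)$. We estimate the rank of a block matrix in two ways.

3) \emph{Lower bound for the diagonal blocks.} For $x\in\fg$, let $\rho_k(x)$ be the rank of $\ad x$ on
\[
X_k:=\fg_{[n-k\Lambda,\,n+k\Lambda]}.
\]
Then $B=\sum_{g\in G}\rho_1(g)$.

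Let $\delta$ be a homogeneous derivation of $\fg$, and let $x$ be homogeneous. Since $\ad(\delta x)=[\delta,\ad x]$, the rank of $\ad(\delta x)$ on an interval of degrees is at most twice the rank of $\ad x$ on this interval enlarged by $|\deg\delta|$ on both sides. Hence Lemma~\ref{uniform} gives
\[
\rho_2(v)\ge B/C_1\quad\text{for every non-zero homogeneous }v\in\fg[c+c_1].
\]

Set $x_j:=[y_j,y'_j]$, and take $P$ with $Px_j\in\fii[c]\setminus\fz$. Then $|\deg P|\le2D+c$. There is a homogeneous $e\in\fii[c_1]$ such that $v:=[e,Px_j]\ne0$. If $P\ne1$, then $v=\pm P[e,x_j]\pm[Pe,x_j]$, and so
\[
B/C_1\le2\rho_3([e,x_j])+\rho_3([Pe,x_j]).
\]
So, whether or not $P=1$, there is a homogeneous $w_j\in\fii[\Lambda]$ with $\rho_3([w_j,x_j])\ge B/(3C_1)$.

At least half of the $w_j$ have the same parity. Let $w\in\fii[\Lambda]$ be a generic linear combination of these; it need not have a definite degree. By semicontinuity of rank,
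\begin{equation}\label{lower}
\sum_j\rho_3([w,x_j])\ge\frac{RB}{6C_1}.
\end{equation}

4) \emph{Upper bound for the whole matrix.} Set $(u_j,v_j):=(y_j,y'_j)$ if $n>0$, and $(u_j,v_j):=(y'_j,y_j)$ otherwise. Thus $u_j$ has degree close to $n$, and $v_j$ has degree close to $-n$. Let $\Omega:X_4^{\oplus R}\to\fg^{\oplus R}$ be the block matrix with entries
\[
\Omega_{ij}=\ad[v_i,u_j]=(\ad v_i)(\ad u_j)\pm(\ad u_j)(\ad v_i).
\]

The matrix of the first summands factors through the map $(f_j)\mapsto\sum_j[u_j,f_j]$. The image of this map lies in $[\fa,\fg]$, in degrees within $5\Lambda$ of $2n$. By \eqref{image} and \eqref{choice}, its dimension is at most $6C_2B$.

The matrix of the second summands factors through the map $(f_j)\mapsto([v_i,f_j])_{i,j}$, with values in $\fg[5\Lambda]^{\oplus R^2}$. By \eqref{choice}, its rank is at most $B$. Thus $\rk\Omega\le(6C_2+1)B$.

Let $\Omega'$ be the block matrix on $X_3^{\oplus R}$ with entries $\ad[w,[v_i,u_j]]$. We have $[w,X_3]\subset X_4$ and
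\[
\Omega'=(\ad w)\,\Omega-S\,\Omega\,S'(\ad w),
\]
where $S$ and $S'$ are diagonal matrices of signs. So $\rk\Omega'\le2(6C_2+1)B$.

Since $w$ commutes with $\fz$, the matrix $\Omega'$ is block triangular. So its rank is at least the sum \eqref{lower}. This contradicts the choice of $R$.
\end{proof}

\begin{Lemma}[Maximal systems]\label{maximal}
There are $r$ and $J$ such that for every $D$ there is $n_D\ge D$ with the following properties.

\emph{a)} For every $m\in[n_D-D,n_D+D]$, there is a system of length $r$ in the range $(m,J)$.

\emph{b)} There is no system of length $r+1$ in the range $(n_D,D)$.
\end{Lemma}

\begin{proof}
We say that $(n,D)$ is \emph{$(r,J)$-good} if $n\ge D$ and a) holds for $n_D=n$. We say that $r$ is \emph{admissible} if there is $J$ such that, for every $D$, some $(r,J)$-good range $(n,D)$ contains no system of length $R$. By Lemma~\ref{short}, $0$ is admissible. No $r\ge R$ is admissible. Take the largest admissible $r$, with its $J$.

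Suppose the lemma fails for this pair. Then there is $D_0$ such that every $(r,J)$-good range $(m,D_0)$ contains a system of length $r+1$. Given $D$, take an $(r,J)$-good range $(n,D+D_0)$ with no system of length $R$. For each $m\in[n-D,n+D]$, the range $(m,D_0)$ is $(r,J)$-good. Hence $(n,D)$ is $(r+1,D_0)$-good. So $r+1$ is admissible, a contradiction.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{main}}
Fix a non-principal ultrafilter on the set of positive integers $D$. Let $\Kee'$ be the corresponding ultrapower of $\Kee$; it is algebraically closed. Let $M_i$ and $M'_i$ be the ultraproducts of the spaces $\fa_{n_D+i}$ and $\fii_{-n_D+i}$, respectively. Then $M:=\bigoplus M_i$ and $M':=\bigoplus M'_i$ are modules over $\fa\otimes\Kee'$, whose components may be infinite-dimensional. The bracket induces a homomorphism of modules
\[
\beta:M\otimes_{\Kee'} M'\longrightarrow\ib\otimes\Kee'.
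\]
By Lemma~\ref{nogaps}, $\beta\ne0$. Dualizing, we get a homomorphism
\[
\varphi:M'\otimes_{\Kee}\ib^{\,*}\longrightarrow M^*,\qquad\varphi(y'\otimes\eta)(y)=\pm\eta(\beta(y,y')).
\]

Let $\Xi^k$ be the span of the images of $\Xi$ under the words of length $\le k$, and set $V^k:=\varphi(M'\otimes\Xi^k)$. By the Leibniz rule, $V^{k+1}=V^k+\sum_g gV^k$. By \eqref{H}, the union of the $\Xi^k$ is $\ib^{\,*}$. In particular, $\ib^{\,*}[J]\subset\Xi^s$ for some $s$.

Fix $i$. For each $D\ge|i|$, take a system of length $r$ in the range $(n_D+i,J)$. In the limit we get homogeneous $y_1,\dots,y_r\in M$ and $y'_1,\dots,y'_r\in M'$. Let $E_i$ be the span of the restrictions to $M_i$ of the functionals $\varphi(y'_l\otimes\eta)$, where $l\le r$ and $\eta\in\ib^{\,*}[J]$. Then
\[
E_i\subset V^s,\qquad\dim_{\Kee'}E_i\le r\dim\ib[J].
\]

Let $y\in M_i$ be homogeneous and annihilated by $E_i$. The degree of $\beta(y,y'_l)$ lies in $[-J,J]$, so $\beta(y,y'_l)=0$ for all $l$. Suppose that $\xi(P\beta(y,y'))\ne0$ for some $\xi\in\Xi$, $P\in\cP\cup\{1\}$ and homogeneous $y'\in M'$. Then, for almost all $D$, representatives of $y$ and $y'$ can be added at the end of the chosen system. This contradicts Lemma~\ref{maximal}~b).

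So every functional in $\varphi(M'\otimes P\Xi)$ vanishes on the common kernel of $E_i$ in $M_i$. Since $E_i$ is finite-dimensional, the restriction of this functional to $M_i$ lies in $E_i$. This holds for every $i$.

Taking $P=1$, we see that $V^0$ is bounded. For $P\in\cP$, we get
\[
PV^0\subset V^0+\varphi(M'\otimes P\Xi)\subset V^s.
\]
By Lemma~\ref{stab}, the image $V$ of $\varphi$ equals $V^N$ for some $N$. So $V$ is a bounded module.

Now interchange the roles of $M$ and $M'$. If $y'\in M'_{-i}$ satisfies $\beta(y_l,y')=0$ for all $l$, then the new pair is added at the beginning of the system. The same argument shows that the image $V'$ of $M\otimes\ib^{\,*}$ in $(M')^*$ is a bounded module.

Suppose $\fii$ kills both $V$ and $V'$. Then $\beta(\fii M,M')=\beta(M,\fii M')=0$, so the image of $\beta$ is central in $\ib\otimes\Kee'$. This is impossible, since $\beta\neq0$ and the center is zero. So one of the bounded modules $V$, $V'$ is not killed by $\fii$. Lemma~\ref{perfect}, applied over $\Kee'$, gives 2). \qed

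\section{Step 4. Finitely generated algebras. Existence of roots}

\begin{Proposition}[The finitely generated case]\label{fg}
A finitely generated simple algebra $\fg$ of polynomial growth is finite-dimensional or is a loop algebra.
\end{Proposition}

\begin{proof}
Apply Theorem~\ref{main} to $\fii=\fa=\fg$. The module $\fg^*$ is irreducible.

In case 1), $\fg$ is one-sided; say, $\dim\fg_{>0}<\infty$. Let $z\in\fg_{>0}$ be even and homogeneous. For a large power $q$ of $p$, the derivation $(\ad z)^q$ kills the generators, and hence is zero. The module $\fg^*$ is generated by its lowest component under $U(\fg_{>0})$. By the PBW theorem, it is finite-dimensional.

In case 2), note that $\fg\otimes\Kee'$ is simple, because the non-zero components of $\fg$ are absolutely simple $\cU_0$-modules. So the bounded module is faithful. By Proposition~\ref{period}, $\fg$ is bounded. It remains to apply Corollary~\ref{loop}.
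\end{proof}

\begin{Proposition}[Roots exist]\label{roots}
Any simple algebra $\fg$ of polynomial growth contains an even $h\in\fg_0$ such that $\ad h$ has a non-zero eigenvalue.
\end{Proposition}

\begin{proof}
Assume the contrary. By the Engel--Jacobson theorem \cite[Ch.~II]{J}, $\fg_0$ acts nilpotently on every $\fg_n$.

Take a homogeneous $w\ne0$ in $\fg$. By simplicity, $w=\sum[u_iw,u'_iw]$ for some $u_i,u'_i\in U(\fg)$. Let $\fa$ be generated by $w$ and the finitely many homogeneous elements of $\fg$ involved in the $u_i$ and $u'_i$. The ideal $\fii$ of $\fa$ generated by $w$ is perfect. Choose $c$ so that $\fa[c]$ contains all these generators.

Let $V$ be a one-sided irreducible subquotient of $\ib$ or $\ib^{\,*}$. We claim that $\fa V=0$. Say, $V_m$ is its lowest component. This is an irreducible $\fa_0$-module with a nilpotent action, so $\fa_{\le0}V_m=0$. By the PBW theorem, the submodule $\fa V$ lies in $V_{>m}$, and hence is zero.

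Now let $Y\subset\ib$ be a submodule with $Y[c]=0$. By \eqref{gap}, its irreducible subquotients are one-sided, hence trivial. By Lemma~\ref{perfect}, $Y$ is central in $\ib$, so $Y=0$. Thus \eqref{H} holds, and case 1) of Theorem~\ref{main} is impossible.

So case 2) holds. We extend the scalars to $\Kee'$, keeping the notation; $\fa_0$ still acts nilpotently on each $\fa_n$. By Proposition~\ref{period}, the $\fa$-module $\fii$ has a non-zero bounded quotient. Since $\fii$ is generated by $w$, it has an irreducible bounded quotient $Q$. This $Q$ is a perfect algebra. By Proposition~\ref{period}, it is finite-dimensional or periodic.

If $Q$ is finite-dimensional, let $C$ be $Q$ with the grading reduced modulo a large $N$. Otherwise, let $C:=Q/(T-1)Q$, where $T$ is an even automorphism of the module $Q$ of degree $N>0$. In both cases, $C$ is a non-zero perfect finite-dimensional $\Zee/N$-graded algebra, and $C_0\simeq Q_0$ acts on it nilpotently. This contradicts Lemma~\ref{kreknin}.
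\end{proof}

\section{Step 5. Simple subquotients. Proof of Theorem~\ref{thA}}

\subsection{The subquotients}\label{sections}
Let $\fg$ be simple of polynomial growth, and fix $h$ as in Proposition~\ref{roots}. A \emph{root vector} is a homogeneous generalized eigenvector of $\ad h$ with a non-zero eigenvalue. The subalgebra generated by the root vectors is an ideal, so it is $\fg$.

By Lemma~\ref{uniform}, we can choose subalgebras $\fa^{(0)}\subset\fa^{(1)}\subset\cdots$ such that
\begin{itemize}
\item $\fa^{(r)}$ is generated by finitely many root vectors and contains $\fg[r]$;
\item every non-zero homogeneous element of $\fg[r]$ generates an ideal of $\fa^{(r)}$ containing $h$.
\end{itemize}

Every root vector of $\fa^{(r)}$ lies in $[h,\fa^{(r)}]$. Hence $\fa^{(r)}$ is perfect, and an ideal of it containing $h$ is the whole algebra. Therefore,
\begin{equation}\label{miss}
\text{every proper ideal of $\fa^{(r)}$ has zero intersection with $\fg[r]$.}
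\end{equation}
So the sum $\fm^{(r)}$ of all proper ideals is proper. The algebra
\[
\fs^{(r)}:=\fa^{(r)}/\fm^{(r)}
\]
is simple, finitely generated, of polynomial growth, and $\fs^{(r)}[r]=\fg[r]$. By Proposition~\ref{fg}, it is finite-dimensional or is a loop algebra. In particular, it is bounded.

\begin{Lemma}[One loop subquotient suffices]\label{oneloop}
If some $\fs^{(k)}$ is infinite-dimensional, then $\fg$ is a loop algebra.
\end{Lemma}

\begin{proof}
Set $\fb:=\fa^{(k)}$. In the loop algebra $\fs^{(k)}$, write $h=\sum[x_i,x'_i]$ with homogeneous $x_i$, $x'_i$ of opposite degrees. Let $T$ be multiplication by $t^N$. Then $h=\sum[T^jx_i,T^{-j}x'_i]$ for every $j$. These equalities lift to $\fb$, since $\fm^{(k)}_0=0$. So $h$ is a sum of brackets of elements of $\fb$ whose degrees are arbitrarily large in absolute value. Hence $h$ kills every finite-dimensional graded $\fb$-module.

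Choose $c$ so that $\fb[c]$ generates $\fb$. Let $\fc\supset\fb$ be the subalgebra generated by $\fg[c]$. For $r\ge\max(k,c)$, consider the $\fb$-module
\[
Q:=\fa^{(r)}/(\fc+\fm^{(r)}).
\]
It is bounded, and $Q[c]=0$. By \eqref{gap}, its irreducible subquotients are one-sided, so they are not periodic. By Proposition~\ref{period}, they are finite-dimensional, and so $h$ kills them. By Lemma~\ref{local}, $h$ acts nilpotently on each $Q_n$.

Thus the subalgebra $\fc+\fm^{(r)}$ contains all root vectors of $\fa^{(r)}$, and hence equals $\fa^{(r)}$. By \eqref{miss}, $\fg[r]\subset\fc$. Since $r$ is arbitrarily large, $\fg=\fc$ is finitely generated. Now apply Proposition~\ref{fg}.
\end{proof}

\subsection{Proof of Theorem~\ref{thA} and Corollary~\ref{corS}}
If $\fg$ is not a loop algebra, then all the $\fs^{(r)}$ are finite-dimensional by Lemma~\ref{oneloop}. This is case 2) of the theorem. Its last assertion is Proposition~\ref{fg}.

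For $p>2$, the relations $[e_i,e_j]=(j-i)e_{i+j}$ show that $\mathfrak{witt}$ is simple as a graded algebra and is generated by the $e_i$ with $|i|\le2$. If $\mathfrak{witt}\subset\fg$, then $\mathfrak{witt}\subset\fa^{(r)}$ for large $r$, and $e_0\notin\fm^{(r)}$. So $\mathfrak{witt}$ embeds in $\fs^{(r)}$, and Lemma~\ref{oneloop} applies. \qed

\section{Step 6. Finiteness of depth. Proof of Theorem~\ref{thB}}

We keep the notation of Subsection~\ref{sections}. The following proposition holds for all $p$, and for superalgebras.

\begin{Proposition}[A criterion for finite depth]\label{depth}
Suppose that every $\fs^{(r)}$ is finite-dimensional and has a proper graded subalgebra of codimension at most $f$, where $f$ does not depend on $r$. Then $\fg$ is one-sided, and $\fm^{(r)}=0$ for large $r$.
\end{Proposition}

\begin{proof}
We may assume that $\dim\fg=\infty$. Fix $k$ with $\dim\fg[k]>f^2$, and $c\ge k$ such that $\fg[c]$ contains generators of $\fa^{(k)}$. For $r\ge c$, let $\fh\subset\fs:=\fs^{(r)}$ be the given subalgebra.

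1) \emph{The subalgebra $\fh$ does not contain $\fs[c]$.} Suppose it does. Then it contains the image $\fb$ of $\fa^{(k)}$, so $\fa^{(k)}$ acts on $\fs/\fh$. The kernel of this action meets $\fg[k]$, since $\dim\fg[k]>f^2$. By \eqref{miss}, the action is trivial. Set
\[
\fh_{(0)}:=\fh,\qquad\fh_{(i+1)}:=\{x\in\fh_{(i)}\mid[x,\fs]\subset\fh_{(i)}\}.
\]
Then $\fb\subset\fh_{(1)}$ and $[\fh_{(i)},\fh_{(j)}]\subset\fh_{(i+j)}$. Being perfect, $\fb$ lies in $\bigcap\fh_{(i)}$. This intersection is a proper ideal of $\fs$, hence zero. But $h\in\fb$, a contradiction.

2) \emph{The module $\fg^*$ has a non-zero smooth vector.} By 1), some non-zero homogeneous $\xi\in\fg^*[c]=\fs^*[c]$ vanishes on $\fh$. The subspace $\fh$ is isotropic for the form $\xi([x,y])$ on $\fs$. So this form has rank at most $2f$.

Consider the non-zero homogeneous $\xi\in\fg^*[c]$ for which the form $\xi([x,y])$ has rank $\le2f$ on $\fg[r]$. They constitute a non-empty closed subset of the projective space of $\fg^*[c]$. These subsets decrease as $r$ grows, so they have a common point $\xi$. For this $\xi$, the form has finite rank on $\fg$. Hence $\xi$ is smooth.

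3) \emph{The algebra $\fg$ is one-sided.} Otherwise, Lemma~\ref{smooth} gives $z\in\fg_m$ and $z'\in\fg_{-m'}$ acting injectively on $\fg^*$, hence surjectively on $\fg$. Then $(\ad z)^{jm'}(\ad z')^{jm}$ is bijective on $\fg_0$ for every $j$. Take $r\ge\max(m,m')$. Since $\fm^{(r)}_0=0$, none of the elements $(\ad z')^{jm}h$ lies in $\fm^{(r)}$. They have distinct degrees, which contradicts $\dim\fs^{(r)}<\infty$.

4) Say, $\fg$ has finite depth. For large $r$, we have $\fg_{\le0}\subset\fg[r]$. Then $\fm^{(r)}$ lies in $\fg_{>r}$ and is $\fg_{\le0}$-stable. So it generates the proper ideal $U(\fg_{>0})\fm^{(r)}$ of $\fg$. Hence $\fm^{(r)}=0$.
\end{proof}

\subsection{Finite-dimensional simple Lie algebras for $p>3$}
We use the following known facts.

(i) Every finite-dimensional simple Lie algebra is of classical, Cartan or Melikyan type; the last occurs only for $p=5$. This is the Block--Wilson--Strade--Premet theorem, see \cite{PS2}.

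(ii) The identity component of the automorphism group of a classical simple Lie algebra is the corresponding adjoint simple group, see \cite{Stb}.

(iii) A simple algebra $\fs$ of Cartan type in $m$ indeterminates, graded or not, has a standard filtration invariant under all automorphisms. Its term $\fs_{(0)}$ has codimension $m$. In the associated graded algebra, $\gr_0$ acts faithfully on $E:=\gr_{-1}$. The derived algebra of $\gr_0$ is $\mathfrak{sl}(E)$ for the series $W$ and $S$, and $\mathfrak{sp}(E)$ for $H$ and $K$. We have $\dim E=m$, except for $K$, where $\dim E=m-1$. A Melikyan algebra has a subalgebra of codimension $5$. See \cite[Ch.~4]{S} and \cite[\S3]{PS1}.

\begin{Lemma}[A bound in terms of $\fs_0$]\label{bound}
Let $p>3$, and let $\fs$ be a finite-dimensional simple $\Zee$-graded Lie algebra with $\dim\fs_0=e$. If $\fs$ is classical, then its rank is at most $e+1$. If $\fs$ is of Cartan type in $m$ indeterminates, then $m\le2e+1$. In all cases, $\fs$ has a proper graded subalgebra whose codimension is bounded in terms of $e$.
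\end{Lemma}

\begin{proof}
The algebra $\fs$ is simple as an ungraded algebra, since the leading terms of any ideal span a graded ideal of the same dimension. The grading is an action of the torus $\Kee^\times$ by automorphisms.

Let $\fs$ be classical. By (ii), this torus acts through a maximal torus of the adjoint group. So $\fs_0$ contains a Cartan subalgebra, whose dimension is at least the rank minus $1$. Hence $\dim\fs$ is bounded, and we take the zero subalgebra.

Let $\fs$ be of Cartan type. By (iii), the terms of the standard filtration are graded. So $E$ is graded, and $\mathfrak{sl}(E)$ or $\mathfrak{sp}(E)$ is a graded subquotient of $\fs$. In the second case, the symplectic form is unique up to a factor, hence homogeneous. Choose a homogeneous basis of $E$, symplectic in the second case. The diagonal matrices have degree $0$. So $e\ge(m-1)/2$, and we take the subalgebra $\fs_{(0)}$.

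Let $\fs$ be a Melikyan algebra. Its subalgebras of codimension $5$ form a non-empty projective variety, on which the torus has a fixed point.
\end{proof}

\subsection{Proof of Theorem~\ref{thB}}
Let $\fg$ be infinite-dimensional and not a loop algebra. By Lemma~\ref{oneloop}, all the $\fs^{(r)}$ are finite-dimensional, and $\fs^{(r)}_0=\fg_0$. By Lemma~\ref{bound}, Proposition~\ref{depth} applies. So, up to reversal of the grading, $\fg$ has finite depth and is the union of the finite-dimensional simple subalgebras $\fa^{(r)}=\fs^{(r)}$, where $r\gg0$.

Their dimensions tend to infinity. By Lemma~\ref{bound}, only finitely many of them are classical, and those of Cartan type have a bounded number of indeterminates. Passing to a subsequence, we get case 3). \qed

\section{On history}

The simple complex vectorial Lie superalgebras are classified in \cite{K2,LSh}. The conjectural list of the complex stringy superalgebras goes back to \cite{KvdL}; for recent work on it, see \cite{CLY}. Corollary~\ref{corS} answers the corresponding modular question in terms of finite-dimensional data.

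Several ideas used above come from earlier work. Mathieu \cite{M2} studies a graded algebra through the forms $\xi([x,y])$, and treats algebras without roots separately. Lemma~\ref{words}~1) is also a standard tool from his work. Local composition series come from \cite{DGK}. The difference equation for traces in Step 1 is an elementary relative of Zhu's recursion \cite{Z}. The passage from a non-trivial centroid to a loop algebra in Corollary~\ref{loop} is a special case of the theory in \cite{ABFP}. The subquotients of Step 5 are modeled on Kegel covers, which Bahturin and Strade \cite{BS} applied to locally finite simple Lie algebras.

\end{document}
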